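\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,booktabs,hyperref}
\numberwithin{equation}{section}
\renewcommand{\arraystretch}{1.3}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fraka}{\mathfrak a}
\newcommand{\frake}{\mathfrak e}
\newcommand{\frakf}{\mathfrak f}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
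\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\sig}{\operatorname{sig}}

\begin{document}

\title{The dimension problem in weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F11, 11F27, 11F80, 11R21, 11G35}

\begin{abstract}
We prove that the space of modular forms of weight one for the Weil representation of a finite quadratic module $A$ of level $N$ has dimension $O(|A|N^{-1/2+\eps})$. The exponent is optimal. For primes $q\equiv 3\pmod 4$ we obtain the asymptotic formula $\dim S_1(\Gamma_1(q))=h(-q)/2+O(q^{2/5+\eps})$, and for arbitrary level and character we lower the exponent $6/7$ of Michel and Venkatesh to $9/14$. The proofs use the uniform Bombieri--Lang theorem of Alp\"oge et al. We also show that there are infinitely many simple lattices of signature $(2,0)$.
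\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $A$ be a finite quadratic module of level $N$, and let $M_{k,A}$ and $S_{k,A}$ be the spaces of modular forms and of cusp forms of weight $k$ for its Weil representation. If $A$ comes from an even lattice of signature $(2,n)$, then $S_{1+n/2,A}$ is the obstruction space for Borcherds products \cite{Bo}. The lattice is called \emph{simple} when this space vanishes. Bruinier, Ehlen and Freitag \cite[Corollary 4.6]{BEF} proved that
\begin{equation}\label{eq:bef}
 \dim S_{k,A}-\dim M_{2-k,A(-1)}=\frac{k-1}{12}\,|A/\{\pm1\}|+O_\eps\big(|A|N^{-1/2+\eps}\big)
\end{equation}
for $k\geq 3/2$ with $2k\equiv-\sig(A)\pmod 4$. They deduced that there are only finitely many simple lattices with $n\geq1$, and they asked what happens for $k=1$ \cite[Remark 4.8]{BEF}.

In weight one the main term disappears, and the two spaces on the left have the same weight. The Riemann--Roch theorem controls only the difference of their dimensions. To bound either one is an old problem, already for modules of prime order. Let $q\equiv3\pmod 4$ be a prime, and let $h(-q)$ be the class number of $\Q(\sqrt{-q})$. Hecke's theta series give $(h(-q)-1)/2=q^{1/2+o(1)}$ newforms of weight one and level $q$. The other newforms are called \emph{exotic}. By the theorem of Deligne and Serre \cite{DS} they belong to Galois representations with projective image $\Alt_4$, $\Sym_4$ or $\Alt_5$, see \cite{Se}.

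Exotic forms are expected to be rare, so that the theta series should give the main term of the dimension \cite{Du}. Duke \cite{Du} obtained the first power saving for the quadratic character, with exponent $11/12$, and Wong \cite{Wo} extended his method. Michel and Venkatesh \cite{MV} proved that $\dim S_1(N,\chi)\ll N^{6/7+\eps}$ for every level $N$ and character $\chi$. For octahedral forms of prime level, Kl\"uners \cite{Kl} reached the exponent $1/2$, and Bhargava and Ghate \cite{BG} obtained bounds on average. For icosahedral forms we know of no improvement of the exponent $6/7$ in the literature.

The purpose of this paper is to bring the exotic forms below the theta series. Our first result says that for $k=1$ each of the two dimensions in \eqref{eq:bef} is bounded by the error term (see Theorem~\ref{thm:weil} and Remark~\ref{rem:sharp}).

\begin{theorem*}
Let $\eps>0$. Every finite quadratic module $A$ of level $N$ satisfies
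\[
 \dim M_{1,A}\ll_\eps |A|\,N^{-1/2+\eps}.
\]
The exponent $-1/2$ cannot be lowered.
\end{theorem*}

For scalar valued forms we obtain the expected main term at prime level, and the expected upper bound for a class of characters that includes all quadratic ones (see Theorem~\ref{thm:scalar} and Corollary~\ref{cor:prime}).

\begin{theorem*}
For primes $q\equiv 3\pmod 4$ we have
\[
 \dim S_1(\Gamma_1(q))=\frac{h(-q)-1}{2}+O_\eps\big(q^{2/5+\eps}\big).
\]
If $N$ is a prime power, or if the order of $\chi$ is prime to $3$, then
\[
 \dim S_1(N,\chi)\ll_\eps N^{1/2+\eps}.
\]
For all $N$ and $\chi$ we have $\dim S_1(N,\chi)\ll_\eps N^{9/14+\eps}$.
\end{theorem*}

We do not reach the error term $O(q^\eps)$ suggested in \cite{Du}, nor the exponent $1/2$ for the remaining characters.

Both theorems depend on one recent result, the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{Al}. We quote it from \cite{BP} as Theorem~\ref{thm:ubl}. According to \cite[Remark 2.17]{BP}, its proof is at present available as a formalization in Lean. We use it once, in the proof of Proposition~\ref{prop:count}.

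The arguments of \cite{Du} and \cite{MV} rest on the approximate orthogonality of Fourier coefficients. We count number fields instead. Consider a quintic field with group $\Alt_5$ that is ramified only at $q$, with inertia of order two. The product of its primes above $q$ contains about $B^4/q^3$ elements of trace zero and size at most $B$. The coefficients $a_3$ and $a_5$ of their characteristic polynomials are divisible by $q^2$ and $q^3$, so they take only about $B^3/q^2$ and $B^5/q^3$ values. We show that, outside a hypersurface of bounded degree, the number of such polynomials with square discriminant is at most
\[
 B^\eps\,(B^3/q^2)\,(B^5/q^3)^{1/5}=B^{4+\eps}/q^{13/5}
\]
up to a constant. Hence there is room for only $O(q^{2/5+\eps})$ fields.

Several parts of this argument have predecessors. Fields are counted through polynomials of trace zero in \cite{Sch}, and many generators of each field are used in \cite{ST}. Congruences on the coefficients that come from ramified primes are the basis of the targeted searches of Jones and Roberts \cite{JR}. Closest to our count of polynomials is the work of Ben-Porath \cite{BP}. He cuts a variety by linear forms until the slices are of general type, applies the uniform Bombieri--Lang theorem to each slice, and uses auxiliary variables to remove a loss from rounding. We cut a high power of the variety, and we do so for each coordinate separately. In this way the divisibility of the coordinates enters the bound.

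Sections \ref{sect:2} and \ref{sect:3} reduce the first theorem to a count of fields and deal with the dihedral forms. The bound for integral points is proved in Section \ref{sect:4} and applied to fields in Section \ref{sect:5}. The dimension estimates follow in Section \ref{sect:6}. In Section \ref{sect:7} we show by an elementary argument that the finiteness theorem of \cite{BEF} fails in weight one.

Throughout, implied constants may depend on $\eps$. We often use that $\prod_{p^n\| N}Cn^C\ll N^\eps$ for every fixed $C$.

\section{Finite quadratic modules}
\label{sect:2}

We keep the conventions of \cite{BEF}. Thus $(A,Q)$ is a finite abelian group with a non-degenerate $\Q/\Z$-valued quadratic form, $(x,y)$ is the associated bilinear form, and the level $N$ is the least positive integer with $NQ=0$. We put $e(z)=e^{2\pi iz}$.

There are no forms of weight one when $\sig(A)$ is odd, so we assume that it is even. The Weil representation on $\C[A]$ is then a representation of $\SL_2(\Z)$. On the standard generators it is given by
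\[
 \rho_A(T)\frake_\gamma=e(-Q(\gamma))\frake_\gamma,\qquad
 \rho_A(S)\frake_\gamma=\frac{e(\sig(A)/8)}{\sqrt{|A|}}\sum_{\delta\in A}e((\gamma,\delta))\frake_\delta .
\]
It factors through $\SL_2(\Z/N\Z)$, and it is the tensor product of the representations $\rho_{A_p}$ of the groups $\SL_2(\Z_p)$, where $A_p$ is the $p$-component of $A$.

The exponent of $A$ is $N$ or $N/2$. Therefore the $m$-torsion subgroup satisfies
\begin{equation}\label{eq:tors}
 |A[m]|=|A|/|mA|\leq 2m|A|/N .
\end{equation}
The following estimate is contained in \cite[Section 4]{BEF}.

\begin{lemma}\label{lem:iso}
The number of $\gamma\in A$ with $Q(\gamma)=0$ is $O(|A|N^{-1/2+\eps})$.
\end{lemma}

\begin{proof}
This number equals $N^{-1}\sum_{\nu\bmod N}\sum_\gamma e(\nu Q(\gamma))$. The inner Gauss sum has absolute value at most $(|A|\,|A[a]|)^{1/2}$, where $a=\gcd(\nu,N)$. By \eqref{eq:tors} the total is at most $\sqrt2\,|A|N^{-1/2}\sum_{a\mid N}a^{-1/2}$.
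\end{proof}

For a finite-dimensional representation $W$ of a finite group $G$ we put $\|W\|=(\dim\End_GW)^{1/2}$. This is the $L^2$-norm of the character. It is subadditive in direct sums, does not increase on passing to a subrepresentation, and satisfies
\begin{equation}\label{eq:cs}
 \dim(W\otimes W')^G\leq\|W\|\,\|W'\|.
\end{equation}
For a finite abelian group $A$, let $o(A)$ be the number of orbits of $\SL_2(\Z)$ on $A\times A$.

\begin{lemma}\label{lem:end}
We have $\|\rho_A\|^2\leq o(A)$.
\end{lemma}

\begin{proof}
The operators $U(x,y)\colon\frake_\gamma\mapsto e((y,\gamma))\frake_{\gamma+x}$ with $x,y\in A$ form a basis of $\End\C[A]$. Conjugation by $\rho_A(T)$ takes $U(x,y)$ to a multiple of $U(x,y-x)$, and conjugation by $\rho_A(S)$ takes it to a multiple of $U(-y,x)$. So an invariant endomorphism is determined by one coefficient from each orbit.
\end{proof}

\begin{lemma}\label{lem:orbits}
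Let $p$ be a prime. The following bounds hold with absolute constants.
\begin{enumerate}
\item If $A$ has level $p^n$ with $n\geq1$, then $o(A)\ll n|A|^2p^{-2n}$.
\item If $A$ has level $p$ and $|A|\geq p^2$, then $o(A)\ll|A|^2p^{-3}$.
\item If $a\geq b\geq0$, then $o(\Z/p^a\Z\oplus\Z/p^b\Z)\leq(a+1)^2p^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(x,y)$ have order $p^j$, where $1\leq j\leq n$. A surjection from $\langle x,y\rangle$ to $\Z/p^j\Z$ maps the orbit of $(x,y)$ onto the set of primitive vectors modulo $p^j$. Hence the orbit has at least $\frac34p^{2j}$ elements. By \eqref{eq:tors} there are at most $4p^{2j-2n}|A|^2$ such pairs. Now sum over $j$. The zero orbit is absorbed because $p^n\leq2|A|$.

(2) Here $A$ is a vector space over $\F_p$. The non-zero dependent pairs form one orbit for each line, and there are at most $2|A|/p\leq2|A|^2/p^3$ lines. The orbit of an independent pair has $p^3-p$ elements.

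(3) We have to count the orbits of pairs $(u,v)\in(\Z/p^a\Z)^2\times(\Z/p^b\Z)^2$. We can move $u$ to one of the $a+1$ vectors $(p^i,0)$. These are fixed by the map $(s,t)\mapsto(s+t,t)$, which has $\sum_{t\bmod p^b}\gcd(t,p^b)\leq(b+1)p^b$ orbits on the vectors $v$.
\end{proof}

\section{Modular forms of weight one}
\label{sect:3}

Let $f$ be a cuspidal newform of weight one, and let $\pi_{f,p}$ be the local components of its automorphic representation. By \cite{DS} there is an irreducible two-dimensional Artin representation $\sigma_f$ with the same $L$-function. Its conductor is the level of $f$, and its determinant is the character of $f$. Its restriction to a decomposition group at $p$ corresponds to $\pi_{f,p}$ under the local Langlands correspondence, see \cite[\S12]{JL}.

We call $f$ \emph{dihedral} if $\sigma_f$ is induced from a quadratic field, and \emph{exotic} otherwise. In the exotic case the projective representation $\bar\sigma_f$ has image $\Alt_4$, $\Sym_4$ or $\Alt_5$.

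\subsection{Local multiplicities}
We define
\[
 m_p(f,A)=\dim\big(\pi_{f,p}\otimes\C[A_p]\big)^{\SL_2(\Z_p)},\qquad m(f,A)=\prod_pm_p(f,A).
\]
These numbers do not change when $f$ is twisted by a Dirichlet character.

Let $p\nmid N$. The $\SL_2(\Z_p)$-invariants of $\pi_{f,p}$ are spanned by the spherical vectors of its twists. Hence $m_p(f,A)\leq1$, and $m_p(f,A)=0$ unless $\bar\sigma_f$ is unramified at $p$.

\begin{lemma}\label{lem:sum}
We have $\dim S_{1,A}\leq\sum_fm(f,A)$, where $f$ runs through the newforms of weight one up to twist.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the union of the spaces $S_1(\Gamma(M))$ over all $M$. It is a smooth representation of $\SL_2(\hat\Z)$, and $S_{1,A}$ is the space of invariants in $\mathcal S\otimes\C[A]$. The adelic holomorphic cusp forms of weight one on $\GL_2$ form the representation $\bigoplus_f\bigotimes'_p\pi_{f,p}$. Restriction to $\SL_2$ maps it equivariantly onto $\mathcal S$, and summands that differ by a twist have the same image. Finally, taking invariants under a compact group is exact.
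\end{proof}

For $n\geq0$ and a representation $\pi$ of $\SL_2(\Z_p)$, we write $\pi^{(n)}$ for the space of vectors fixed by the kernel of reduction modulo $p^n$.

\begin{lemma}\label{lem:mp}
Let $A_p$ have level $p^n$ with $n\geq1$. Then $m_p(f,A)\ll n^3|A_p|p^{-n}$. If $n=1$ and $|A_p|\geq p^2$, then $m_p(f,A)\ll|A_p|p^{-3/2}$.
\end{lemma}

\begin{proof}
Put $\pi=\pi_{f,p}$. By \eqref{eq:cs} and Lemmas \ref{lem:end} and \ref{lem:orbits}, it suffices to show that $\pi^{(n)}$ has $O(n^2)$ irreducible constituents, counted with multiplicity. The trivial representation occurs at most once.

Let $j\geq1$. The kernel of reduction modulo $p^j$ is conjugate in $\GL_2(\Q_p)$ to the kernel of the homomorphism
\[
 \big\{g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(\Z_p);\ p^{2j}\mid c\big\}\longrightarrow\Z_p^\times\times(\Z/p^j\Z)^\times,\qquad g\mapsto(\det g,d).
\]
The invariants of the latter kernel split into eigenspaces for characters $\chi(\det g)\nu(d)$. The product $\chi^2\nu$ is prescribed by the central character, so at most $4p^j$ characters occur. By the theory of local newforms \cite{Ca}, applied to $\pi\otimes\chi^{-1}$, each eigenspace has dimension at most $2j+1$. Thus $\dim\pi^{(j)}\leq4(2j+1)p^j$.

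Now consider an irreducible representation of $\SL_2(\Z_p)$ of exact level $p^j$. The conjugates of $T^{p^{j-1}}$ topologically generate the kernel of reduction modulo $p^{j-1}$. So $T$ has an eigenvalue $\zeta$ of order $p^j$. Conjugation by diagonal matrices shows that $\zeta^{a^2}$ is an eigenvalue for every unit $a$. The dimension is therefore at least $p^j/8$, and $\pi$ has at most $32(2j+1)$ constituents of exact level $p^j$.
\end{proof}

\begin{lemma}\label{lem:rankone}
Let $f$ be exotic, and let $p\geq7$ be a prime with $|A_p|=p$. If $m_p(f,A)\neq0$, then the inertia group of $\bar\sigma_f$ at $p$ has order $2$.
\end{lemma}

\begin{proof}
Since $\bar\sigma_f$ is tame at $p$, we may twist so that $\sigma_f$ is tame at $p$. Inertia then acts by two characters $\theta_1,\theta_2$. Either both are characters of $\F_p^\times$ and $\pi_{f,p}$ is a principal series, or they are distinct conjugate characters of $\F_{p^2}^\times$ and $\pi_{f,p}$ is supercuspidal of depth zero.

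The central character is trivial on $1+p\Z_p$, so $\pi_{f,p}^{(1)}$ is the space of invariants of $1+p\operatorname{Mat}_2(\Z_p)$. It is the induced, respectively cuspidal, representation of $\GL_2(\F_p)$ attached to $\theta_1,\theta_2$. On the other hand, $\rho_{A_p}$ is a sum of two irreducible representations of dimensions $(p\pm1)/2$. By the character table of $\SL_2(\F_p)$, see \cite[\S5.2]{FH}, constituents of these dimensions occur in $\pi_{f,p}^{(1)}$ only if $\theta_1/\theta_2$ has order $2$.
\end{proof}

\subsection{Dihedral forms}

\begin{proposition}\label{prop:dih}
The sum of the numbers $m(f,A)$ over the dihedral newforms up to twist is $O(|A|N^{-1/2+\eps})$.
\end{proposition}

\begin{proof}
Let $\sigma_f$ be induced from a character $\psi$ of the idele class group of a quadratic field $K$. We denote the discriminant of $K$ by $D$ and its conjugation by $\iota$. If $m(f,A)\neq0$, then every prime factor of $D$ divides $N$. This leaves $O(N^\eps)$ fields, and we fix one of them.

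Let $\eta_p$ be the restriction of $\psi$ to the group of units of norm one in $\calO_p=\calO_K\otimes\Z_p$. The character $\psi/\psi^\iota$ determines $f$ up to twist, and on $\calO_p^\times$ it is given by $u\mapsto\eta_p(u/u^\iota)$. So the number of twist classes with given $(\eta_p)_p$ is at most the narrow class number of $K$, which is $O(|D|^{1/2+\eps})$. If $m(f,A)\neq0$ and $p\nmid N$, then $K$ and $\psi/\psi^\iota$ are unramified at $p$, and hence $\eta_p=1$.

Let $p^n\|N$ with $n\geq1$. We claim that the restriction of $\pi_{f,p}$ to $\SL_2(\Z_p)$ is a representation $W(\eta_p)$ that depends only on $\eta_p$, and that
\begin{equation}\label{eq:claim}
 \Big\|\bigoplus_\eta W(\eta)^{(n)}\Big\|\ll n\,p^{n/2}\gcd(p,D)^{-1/2}.
\end{equation}

If $p$ splits, then $W(\eta)$ is induced from the character $\eta$ of the upper triangular subgroup. The sum in \eqref{eq:claim} is the space of functions on the primitive vectors in $(\Z/p^n\Z)^2$. The square of its norm is the number of orbits on pairs of such vectors, and Lemma \ref{lem:orbits}~(3) applies.

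If $K_p$ is a field, we use the construction of $\pi_{f,p}$ in \cite[\S1 and Theorem 4.6]{JL}. It shows that $W(\eta)$ is the $\eta$-isotypic part of the sum of the two Weil representations on the Schwartz space of $K_p$ for the forms $r\Nm$, where $r\in\Q_p^\times/\Nm K_p^\times$. We choose $r$ of valuation $0$ or $1$, and of valuation $0$ if $p\mid D$. A function fixed by the kernel of reduction modulo $p^n$ is supported in the fractional ideal
\[
 \fraka=\{x\in K_p;\ p^nr\Nm(x)\in\Z_p\},
\]
and so is its Fourier transform. It therefore lies in the Weil representation of $\Lambda'/\Lambda$, or its dual, for any even lattice $\Lambda$ whose dual lattice $\Lambda'$ contains $\fraka$.

For odd $p$ we can take $\Lambda'=\fraka$. Then $\Lambda'/\Lambda\cong(\Z/p^j\Z)^2$ with $j\in\{n-1,n\}$ if $p$ is inert, and $\Lambda'/\Lambda\cong\Z/p^n\Z\oplus\Z/p^{n-1}\Z$ if $p$ is ramified. For $p=2$ we take $\Lambda=2^{\lceil(n+1)/2\rceil}\calO_2$. Then $\Lambda'/\Lambda$ has two generators and order $O(2^{2n})$. In each case \eqref{eq:claim} follows from Lemmas \ref{lem:end} and \ref{lem:orbits}~(3).

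By \eqref{eq:cs}, \eqref{eq:claim} and Lemma \ref{lem:orbits}~(1) we have
\[
 \sum_\eta\dim\big(W(\eta)\otimes\C[A_p]\big)^{\SL_2(\Z_p)}\ll n^2|A_p|\,p^{-n/2}\gcd(p,D)^{-1/2}.
\]
The product over $p\mid N$ is $O(|A|N^{-1/2+\eps}|D|^{-1/2})$. Multiplying by the narrow class number gives the assertion.
\end{proof}

The corresponding bound for scalar valued forms is known, see \cite{MV}. We include the short proof.

\begin{lemma}\label{lem:dihscalar}
There are $O(N^{1/2+\eps})$ dihedral newforms of level dividing $N$ with a given character.
\end{lemma}

\begin{proof}
Let $K$, $D$ and $\psi$ be as above, and let $\frakf$ be the finite part of the conductor of $\psi$. Since $|D|\Nm\frakf$ divides $N$, there are $O(N^\eps)$ pairs $(K,\frakf)$. Write $\frakf\cap\Z=a\Z$, so that $a^2\geq\Nm\frakf$. The determinant of $\sigma_f$ prescribes $\psi$ on the subgroup $(\Z/a\Z)^\times$ of $(\calO_K/\frakf)^\times$. The number of possible $\psi$ is thus $\ll|D|^{1/2+\eps}\Nm\frakf/\varphi(a)\ll N^{1/2+\eps}$.
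\end{proof}

\section{Integral points}
\label{sect:4}

An irreducible variety of positive dimension is said to be of general type if a smooth projective model of it has big canonical class. We state the uniform Bombieri--Lang theorem as in \cite[Theorem 2.16]{BP}.

\begin{theorem}[\cite{Al}]\label{thm:ubl}
For every $d\geq1$ there is a constant $C_d$ with the following property. Let $n\leq d$, and let $V\subset\bar\Q^n$ be defined by polynomials of degree at most $d$. Then $V\cap\Q^n$ is covered by at most $C_d$ irreducible closed subsets of $V$. Each of them is defined by polynomials of degree at most $C_d$, and each is either a point or a variety of positive dimension that is not of general type.
\end{theorem}

For a closed subset $V\subset\C^n$ and $b\geq1$, let $Z_b(V)$ be the union of the irreducible closed subsets of $V$ of positive dimension and degree at most $b$ that are not of general type. The next lemma is due to Davidson and Wooley. It is stated for projective varieties in \cite[Lemma 2.18]{BP}, and the affine version follows by taking closures.

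\begin{lemma}\label{lem:dw}
Let $V\subset\C^n$ be closed and irreducible.
\begin{enumerate}
\item If $V$ is of general type, then $Z_b(V)$ is not Zariski dense in $V$.
\item For every morphism $\Phi\colon V\to\C^m$, the set $\bigcup_cZ_b(\Phi^{-1}(c))$ is constructible.
\end{enumerate}
\end{lemma}

For a rational form $\omega$ of top degree, $|\omega|^2$ denotes the measure $|\omega\wedge\bar\omega|$ on the smooth complex points. The proof of the following proposition uses the slicing method of \cite[Proposition 3.6]{BP}. We recognize the slices as varieties of general type by the classical fact that a square integrable rational form of top degree is regular on every smooth projective model.

\begin{proposition}\label{prop:count}
Let $X\subset\C^r$ be an irreducible closed subvariety of positive dimension defined over $\bar\Q$, and let $\omega\neq0$ be a rational form of top degree on $X$. Let $\delta_1,\dots,\delta_r\geq0$ satisfy
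\begin{equation}\label{eq:int}
 \int_X\prod_{j=1}^r(1+|z_j|^2)^{-\delta_j}\,|\omega|^2<\infty .
\end{equation}
For every $\eps>0$ there is a constant $C$ with the following property. Given $\mu_j\in\bar\Q^\times$ and $H_j\geq1$, put
\[
 \Sigma=\{z\in X;\ z_j/\mu_j\in\Z\cap[-H_j,H_j]\text{ for all }j\}.
\]
Then there is a polynomial $P$ of degree at most $C$, not identically zero on $X$, such that
\[
 |\{z\in\Sigma;\ P(z)\neq0\}|\leq C\prod_{j=1}^rH_j^{\delta_j+\eps}.
\]
\end{proposition}

It is essential that $C$ does not depend on the $\mu_j$ or the $H_j$.

\begin{proof}
Fix an integer $k\geq2/\eps$ and put $m_j=\lceil k\delta_j\rceil+1$. For $z=(z^{(1)},\dots,z^{(k)})\in X^k$, let $u_j\in\C^k$ be the column of the $j$-th coordinates of the $z^{(i)}$. Let $\mathcal M$ be the affine space of tuples $M=(M_1,\dots,M_r)$, where $M_j$ is an $m_j\times k$ matrix. On the irreducible variety $Y=\mathcal M\times X^k$ we consider the morphism
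\[
 \Phi(M,z)=(M,\phi_M(z)),\qquad \phi_M(z)=(M_1u_1,\dots,M_ru_r).
\]
Let $\Omega$ be the exterior product of the standard volume form on $\mathcal M$ with the $k$ copies of $\omega$.

We first show that
\begin{equation}\label{eq:l2}
 \int_Y(1+|z|^2)\,e^{-|\Phi(M,z)|^2}\,|\Omega|^2<\infty ,
\end{equation}
where $|\cdot|$ is the Euclidean norm. For $u\in\C^k$, the integral of $e^{-|a|^2-|au|^2}$ over all rows $a\in\C^k$ is $\pi^k(1+|u|^2)^{-1}$. So the integral in \eqref{eq:l2} is a constant multiple of
\[
 \int_{X^k}(1+|z|^2)\prod_j(1+|u_j|^2)^{-m_j}\,|\omega|^2\cdots|\omega|^2 .
\]
We have $1+|z|^2\leq\prod_j(1+|u_j|^2)$ and $(1+|u_j|^2)^k\geq\prod_i(1+|z_j^{(i)}|^2)$. Since $m_j-1\geq k\delta_j$, the last integral is at most the $k$-th power of \eqref{eq:int}.

Next we show that for every $b$ the set $Z_b=\bigcup_cZ_b(\Phi^{-1}(c))$ is not dense in $Y$. Otherwise it contains a dense open subset $Y^\circ$, by Lemma \ref{lem:dw}~(2). Let $\eta\neq0$ be a rational form of top degree on the closure of $\Phi(Y)$. After shrinking $Y^\circ$, we may assume that $\Phi\colon Y^\circ\to\Phi(Y^\circ)$ is a smooth morphism of smooth varieties on which $\Omega$ and $\eta$ have neither zeros nor poles. Division of $\Omega$ by $\Phi^*\eta$ gives a nowhere vanishing form $\Omega_c$ of top degree on each fibre $Y_c^\circ$. By \eqref{eq:l2} and Fubini's theorem there is a $c\in\Phi(Y^\circ)$ with
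\[
 \int_{Y_c^\circ}(1+|z|^2)\,|\Omega_c|^2<\infty .
\]
Let $V$ be an irreducible component of $\Phi^{-1}(c)$ that meets $Y^\circ$. As $Y_c^\circ$ is smooth, no other component meets $V\cap Y^\circ$. Hence $V\cap Y^\circ\subset Z_b(V)$, and in particular $\dim V>0$. The forms $\Omega_c$ and $z_j^{(i)}\Omega_c$ are square integrable on $V$, so they are regular on a smooth projective model. Their quotients generate the function field of $V$, because $M$ is constant on $V$. Thus $V$ is of general type. This contradicts Lemma \ref{lem:dw}~(1).

The fibres of the maps $\phi_M$ are defined in $\C^{rk}$ by equations of bounded degree. This remains true when each coordinate $z_j^{(i)}$ is divided by $\mu_j$, which turns the points of $\Sigma^k$ into integral points. So Theorem \ref{thm:ubl} provides constants $b$ and $C'$, depending only on $X$ and $k$, such that for integral $M$ each fibre of $\phi_M$ contains at most $C'$ points $z\in\Sigma^k$ with $(M,z)\notin Z_b$.

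Choose a polynomial that vanishes on $Z_b$ but not on all of $Y$. Then fix an integral $M$ for which its restriction $F$ to $\{M\}\times X^k$ is not identically zero. These choices are independent of the $\mu_j$ and $H_j$. Each entry of $M_ju_j$ takes $O(H_j)$ values on $\Sigma^k$. Consequently
\begin{equation}\label{eq:power}
 |\{z\in\Sigma^k;\ F(z)\neq0\}|\ll\prod_jH_j^{m_j}.
\end{equation}

Let $s$ be the minimum of $|\{z\in\Sigma;\ P(z)\neq0\}|$ over the polynomials $P$ of degree at most $\deg F$ that are not identically zero on $X$. We claim that the left hand side of \eqref{eq:power} is at least $s^k$. Suppose that $z^{(1)},\dots,z^{(i-1)}\in\Sigma$ have been chosen so that $F$ is not identically zero as a function of the remaining points of $X$. There is a $w\in X^{k-i}$ for which $P=F(z^{(1)},\dots,z^{(i-1)},\,\cdot\,,w)$ is not identically zero on $X$. Each of the at least $s$ points $z^{(i)}\in\Sigma$ with $P(z^{(i)})\neq0$ allows us to continue. This proves the claim. The proposition follows on taking $k$-th roots, since $m_j/k\leq\delta_j+\eps$.
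\end{proof}

\section{Quartic and quintic fields}
\label{sect:5}

Let $n\in\{4,5\}$, and let $V\subset\C^n$ be the hyperplane $x_1+\dots+x_n=0$. We write $a_2,\dots,a_n$ for the elementary symmetric functions on $V$, and we put $a_0=\prod_{i<j}(x_i-x_j)$. The index $j$ will run through $\{0,2,\dots,n\}$, and $w_j$ denotes the degree of $a_j$.

The map $a=(a_j)_j$ identifies $V/\Alt_n$ with the hypersurface $X\subset\C^n$ on which $a_0^2$ equals the discriminant. The form $dx_1\wedge\dots\wedge dx_{n-1}$ is invariant under $\Alt_n$, so it is the pullback of a rational form $\omega$ on $X$.

\subsection{Admissible weights}

\begin{definition}
A tuple $\delta=(\delta_j)$ of non-negative numbers is \emph{admissible} if $\sum_jw_j\delta_j=n-1$ and if $\prod_j|a_j|^{-2t\delta_j}$ is locally integrable on $V\setminus\{0\}$ for all $0<t<1$.
\end{definition}

If $\delta$ is admissible, then \eqref{eq:int} holds for the exponents $\delta_j+\eps$. Indeed, the roots of a polynomial are bounded in terms of its coefficients, which gives $\prod_j(1+|a_j(x)|^2)\gg|x|$. By homogeneity, the shell $R\leq|x|\leq2R$ with $R\geq1$ then contributes $O_t(R^{2(n-1)(1-t)-\eps})$ to the integral. It remains to choose $t$ close to $1$.

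\begin{lemma}\label{lem:adm}
The seven tuples $\delta$ in Table \ref{tab:exp} are admissible.
\end{lemma}

\begin{table}[h]
\centering
\caption{\label{tab:exp}Admissible weights, and the resulting exponents for each cycle type of inertia. Weights that are not listed are zero. An asterisk marks the choice $s_p=0$ in Proposition \ref{prop:fields}.}
\begin{tabular}{lcccc}
\toprule
$n=4$ & $(2,1,1)$ & $(2,2)$ & $(3,1)$ & $(4)$\\
\midrule
$\delta_2=1,\ \delta_3=1/3$ & $1/2^*$ & $1/3$ & $1/3$ & $1/6$\\
$\delta_0=1/2$ & $1/4^*$ & $1/2^*$ & $1/2^*$ & $3/4^*$\\
\midrule
$n=5$ & & $(2,2,1)$ & $(3,1,1)$ & $(5)$\\
\midrule
$\delta_3=1,\ \delta_5=1/5$ & & $2/5$ & $1^*$ & $4/5$\\
$\delta_2=1,\ \delta_5=2/5$ & & $4/5$ & $2/5$ & $3/5$\\
$\delta_2=1,\ \delta_3=2/3$ & & $2/3$ & $2/3$ & $1/3$\\
$\delta_2=1/2,\ \delta_3=1$ & & $1/2$ & $1^*$ & $1/2$\\
$\delta_0=2/5$ & & $3/5^*$ & $3/5^*$ & $6/5^*$\\
\bottomrule
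\end{tabular}
\end{table}

\begin{proof}
The condition on the degrees is clear. All weights are at most $1$, so integrability holds wherever the functions involved define a reduced divisor with normal crossings. On $V$ we have $-2a_2=\sum x_i^2$ and $3a_3=\sum x_i^3$.

Suppose that $\delta_0=2/n$, and put $g_i=\prod_{l\neq i}(x_i-x_l)$. Each $g_i$ is a product of independent linear forms, and $\prod_i|g_i|=|a_0|^2$. The inequality of the means gives $|a_0|^{-4t/n}\leq\sum_i|g_i|^{-2t}$, which is locally integrable.

Let $n=4$. In the coordinates $u=x_1+x_2$, $v=x_1+x_3$, $w=x_1+x_4$ we have $-2a_2=u^2+v^2+w^2$ and $a_3=uvw$. So $a_2a_3$ has normal crossings outside $0$.

Let $n=5$. At a critical point of $a_3$ all $x_i^2$ are equal, which forces $x=0$ because $n$ is odd. If $da_2$ and $da_3$ are dependent at $x$, then the $x_i$ take at most two values. Then $x$ is a multiple of a real vector, and $a_2(x)=0$ implies $x=0$. So $a_2a_3$ has normal crossings outside $0$. The same holds for $a_2a_5$. Indeed, at most three coordinates of a non-zero point vanish, any three coordinates are independent on $V$, and $a_2$ is non-degenerate on every intersection of coordinate hyperplanes.

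It remains to treat $\delta_3=1$, $\delta_5=1/5$. Since $|a_5|^{-2t/5}\leq\sum_i|x_i|^{-2t}$, it is enough to consider $|a_3x_5|^{-2t}$ near a point $x\neq0$ with $a_3=x_5=0$. The forms $\ell_1=x_2+x_3$, $\ell_2=x_1+x_3$, $\ell_3=x_1+x_2$ and $x_5$ are coordinates on $V$, and
\[
 a_3=x_5g-\ell_1\ell_2\ell_3
\]
for a quadratic form $g$. If only one $\ell_i$ vanishes at $x$, then $a_3=0$ and $x_5=0$ meet transversally. If two of them vanish, then $g(x)\neq0$, because $x$ is not a critical point of $a_3$. In suitable local coordinates $a_3x_5$ is then a unit times $z(z-uv)$. For $1/2<t<1$, the integral of $|z(z-uv)|^{-2t}$ over $z\in\C$ is a constant multiple of $|uv|^{2-4t}$. This is locally integrable in $u$ and $v$.
\end{proof}

\subsection{Fields with given ramification}
Let $K$ be a field of degree $n$ and discriminant $D$, and let $p\geq7$ be a ramified prime. The ramification is tame. Inertia is generated by a permutation of the $n$ embeddings of $K$, and a prime $\frakp\mid p$ with ramification index $e$ and residue degree $f$ accounts for $f$ cycles of length $e$. The exponent $d_p$ of $p$ in $D$ is $n$ minus the number of cycles.

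Choose a number $0\leq s_p<1$. Let $\lambda_1\leq\dots\leq\lambda_n$ be the list in which each cycle of length $e$ contributes $e$ copies of $\lceil s_pe\rceil/e$. We put
\begin{gather*}
 c_p=\frac{d_p}2+\lambda_1+\dots+\lambda_n-\lceil s_p\rceil,\\
 b_{0,p}=\frac{d_p}2,\qquad b_{j,p}=\lceil\lambda_1+\dots+\lambda_j\rceil\quad(2\leq j\leq n).
\end{gather*}
For $s_p=0$ we have $c_p=d_p/2$ and $b_{j,p}=0$ for $j\geq2$. The other choices that we need are given in Table \ref{tab:local}. In all cases $b_{j,p}\leq w_jc_p$.

\begin{table}[h]
\centering
\caption{\label{tab:local}Local data for $s_p>0$.}
\begin{tabular}{lcccccc}
\toprule
cycle type & $(2,2)$ & $(3,1)$ & $(4)$ & $(2,2,1)$ & $(3,1,1)$ & $(5)$\\
\midrule
$s_p$ & $1/2$ & $2/3$ & $1/4$ & $1/2$ & $2/3$ & $1/5$\\
$c_p$ & $2$ & $3$ & $3/2$ & $3$ & $4$ & $2$\\
$b_{2,p}$ & $1$ & $2$ & $1$ & $1$ & $2$ & $1$\\
$b_{3,p}$ & $2$ & $2$ & $1$ & $2$ & $2$ & $1$\\
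$b_{5,p}$ & & & & $3$ & $4$ & $1$\\
\bottomrule
\end{tabular}
\end{table}

\begin{proposition}\label{prop:fields}
Let $\delta$ be admissible, and let $R$ be squarefree and prime to $30$. For each $p\mid R$ fix a non-trivial cycle type, and let $s_p$ be $0$ or the value in Table \ref{tab:local}. Consider the fields of degree $n$ that have these cycle types at the primes $p\mid R$ and are unramified at the primes $p\nmid30R$. Their number is
\[
 \ll_{\delta,\eps}R^\eps\prod_{p\mid R}p^{\,c_p-\sum_j\delta_jb_{j,p}}.
\]
\end{proposition}

\begin{proof}
The exponents of $2$, $3$ and $5$ in the discriminant are bounded, so we may fix the discriminant $D$. Put
\[
 \Delta=\prod_{p\mid R}p^{c_p},\qquad \mu_0=\sqrt D,\qquad \mu_j=\prod_{p\mid R}p^{b_{j,p}}\quad(2\leq j\leq n).
\]
For a field $K$ as in the statement, let $\Lambda_K$ be the set of elements of trace zero in the ideal
\[
 \fraka=\prod_{p\mid R}\ \prod_{\frakp\mid p}\frakp^{\lceil s_pe(\frakp)\rceil}.
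\]
By ordering the complex embeddings of $K$, we view $\Lambda_K$ as a Euclidean lattice of rank $n-1$ that spans $V$ over $\C$.

The conjugates of an $x\in\fraka$ in $\bar\Q_p$, suitably ordered, have valuations at least $\lambda_1,\dots,\lambda_n$. Moreover, the discriminant of $x$ is $D$ times the square of an integer. Therefore
\begin{equation}\label{eq:div}
 a_j(x)\in\mu_j\Z\qquad\text{for all $x\in\Lambda_K$ and all $j$}.
\end{equation}
The covolume of $\fraka$ is $|D|^{1/2}\Nm\fraka$, and the traces of its elements are divisible by every $p$ with $s_p>0$. Hence $\Lambda_K$ has covolume $O(\Delta)$. By Minkowski's theorem it has a basis $v_1,\dots,v_{n-1}$ with $\prod_i|v_i|\ll\Delta$. Non-zero algebraic integers have length at least $1$, so also $|v_i|\ll\Delta$ for each $i$.

Put $B=\kappa\Delta$, with a large constant $\kappa$ to be chosen, and consider the box
\[
 \mathcal B_K=\Big\{\sum_in_iv_i;\ n_i\in\Z,\ |n_i|\leq B/|v_i|\Big\}.
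\]
It has $\gg B^{n-1}/\Delta$ elements, and on it $|a_j|\ll B^{w_j}$. By \eqref{eq:div}, the sets $a(\mathcal B_K)$ for all the fields $K$ lie in one set $\Sigma$ as in Proposition \ref{prop:count}, with $1\leq H_j\ll B^{w_j}/|\mu_j|$. We apply that proposition with the exponents $\delta_j+\eps$. It gives a polynomial $P$, whose degree is bounded in terms of $\delta$ and $\eps$ alone, such that
\begin{equation}\label{eq:upper}
 |\{z\in\Sigma;\ P(z)\neq0\}|\ll B^{n-1+O(\eps)}\prod_j|\mu_j|^{-\delta_j}.
\end{equation}

The function $a_0(x)P(a(x))$ is a non-zero polynomial of bounded degree in $n_1,\dots,n_{n-1}$. We choose $\kappa$ so that each $n_i$ takes at least $2n$ times as many values as this degree bound. The polynomial is then non-zero on at least half of $\mathcal B_K$. An element $x$ with $a_0(x)\neq0$ generates $K$. So the point $a(x)$ determines $K$ up to isomorphism, and it determines $x$ up to $n$ possibilities.

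Each field thus contributes $\gg B^{n-1}/\Delta$ points to the left hand side of \eqref{eq:upper}, and different fields contribute different points. The number of fields is therefore $\ll\Delta^{1+O(\eps)}\prod_j|\mu_j|^{-\delta_j}$. Since $\Delta\leq R^4$, this is the assertion.
\end{proof}

The exponents $c_p-\sum_j\delta_jb_{j,p}$ are those recorded in Table \ref{tab:exp}. For instance, the three smallest entries for $n=5$ are
\[
 3-2-\tfrac15\cdot3=\tfrac25,\qquad 4-2-\tfrac25\cdot4=\tfrac25,\qquad 2-1-\tfrac23\cdot1=\tfrac13 .
\]
Every row of the table gives an upper bound, and so does every weighted geometric mean of these bounds. By the group of a field we mean the Galois group of its normal closure.

\begin{theorem}\label{thm:fields}
Let $R$ be squarefree and prime to $30$. We consider fields that are unramified at all primes $p\nmid30R$.
\begin{enumerate}
\item There are $O(R^{2/5+\eps})$ such quartic fields.
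\item Let $R=R_2R_3R_5$. The number of such quintic fields with group $\Alt_5$ and with inertia of order $e$ at the primes dividing $R_e$ is $O(R^\eps R_2^\alpha R_3^\beta R_5^\gamma)$, where $(\alpha,\beta,\gamma)$ is any of the triples
\begin{gather*}
 \big(\tfrac25,1,\tfrac45\big),\qquad\big(\tfrac45,\tfrac25,\tfrac35\big),\qquad\big(\tfrac23,\tfrac23,\tfrac13\big),\\
 \big(\tfrac12,1,\tfrac12\big),\qquad\big(\tfrac9{20},\tfrac9{10},\tfrac9{10}\big),\qquad\big(\tfrac9{14},\tfrac9{14},\tfrac9{14}\big).
\end{gather*}
\end{enumerate}
\end{theorem}

\begin{proof}
(1) There are $O(R^\eps)$ ways to choose the ramified primes and their cycle types. The mean of the two rows for $n=4$ with weights $3/5$ and $2/5$ has all entries equal to $2/5$.

(2) The first four triples are the first four rows for $n=5$. The fifth is the mean of the first and the last row with weights $3/4$ and $1/4$. The sixth is the mean of the third and the last row with weights $9/14$ and $5/14$.
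\end{proof}

\section{Dimension estimates}
\label{sect:6}

If $f$ is exotic, then $\bar\sigma_f$ cuts out the normal closure of a quartic field, or of a quintic field with group $\Alt_5$. Isomorphic finite subgroups of $\PGL_2(\C)$ are conjugate, and $\bar\sigma_f$ determines $f$ up to twist. So each field belongs to a bounded number of twist classes of newforms. Combining the preceding sections, we obtain the main result.

\begin{theorem}\label{thm:weil}
For every finite quadratic module $A$ of level $N$ we have
\[
 \dim M_{1,A}\ll_\eps|A|\,N^{-1/2+\eps}.
\]
\end{theorem}

\begin{proof}
The constant term of a form in $M_{1,A}$ is supported on the $\gamma$ with $Q(\gamma)=0$. By Lemma \ref{lem:iso} it is therefore enough to treat $S_{1,A}$. By Lemma \ref{lem:sum} and Proposition \ref{prop:dih}, it remains to bound the sum of the $m(f,A)$ over the exotic newforms up to twist.

We divide the primes $p\geq7$ dividing $N$ into three classes. Let $N_1$ be the product of those with $|A_p|=p$, let $N_2$ be the product of those with $p\|N$ and $|A_p|\geq p^2$, and let $N_3$ be the product of those with $p^2\mid N$. Then $N_1N_2N_3^2\leq N$. Lemma \ref{lem:mp} gives
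\[
 m(f,A)\ll|A|\,N^{-1+\eps}N_2^{-1/2}.
\]
If $m(f,A)\neq0$, then $\bar\sigma_f$ is unramified at the primes not dividing $N$. By Lemma \ref{lem:rankone}, its inertia has order $2$ at the primes dividing $N_1$. We apply Theorem \ref{thm:fields}, with the triple $(\frac25,1,\frac45)$, to each of the $O(N^\eps)$ patterns of ramification. This shows that $O(N^\eps N_1^{2/5}N_2N_3)$ twist classes contribute. The sum is thus
\[
 \ll|A|\,N^{-1+2\eps}N_1^{2/5}N_2^{1/2}N_3\leq|A|\,N^{-1/2+2\eps}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:sharp}
Let $q\equiv3\pmod4$ be a prime. The positive definite even binary lattices $L$ of determinant $q$ form one genus. Their vector valued theta series lie in $M_{1,A}$ for $A=(L'/L)(-1)$, a module with $|A|=N=q$. The zero components of these series span a space of dimension $(h(-q)+1)/2$, which is $\gg q^{1/2-\eps}$ by Siegel's theorem. So the exponent in Theorem \ref{thm:weil} is optimal.
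\end{remark}

We turn to scalar valued forms. Let $S_1^{\mathrm{ex}}(N,\chi)$ be the subspace of $S_1(N,\chi)$ spanned by the exotic newforms of level dividing $N$ and their oldforms.

\begin{theorem}\label{thm:scalar}
We have $\dim S_1^{\mathrm{ex}}(N,\chi)\ll_\eps N^{\vartheta+\eps}$ and $\dim S_1(N,\chi)\ll_\eps N^{\max(\vartheta,1/2)+\eps}$, where one can take
\[
 \vartheta=\begin{cases}
 2/5,&\text{if $N$ is a prime power, or if $N$ is squarefree and $\chi$ is quadratic},\\
 9/20,&\text{if $\chi$ is quadratic},\\
 1/2,&\text{if the order of $\chi$ is prime to $3$},\\
 9/14,&\text{in all cases}.
 \end{cases}
\]
\end{theorem}

\begin{proof}
Each newform contributes $O(N^\eps)$ to the dimension. So the second bound follows from the first and Lemma \ref{lem:dihscalar}. Two newforms of level dividing $N$ with the same character and the same projective representation differ by a quadratic twist that is unramified at the primes not dividing $N$. There are $O(N^\eps)$ such twists. It is therefore enough to count the fields attached to the exotic forms, and we may fix their pattern of ramification. The quartic fields are covered by Theorem \ref{thm:fields}~(1).

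For the quintic fields we use the notation of Theorem \ref{thm:fields}~(2). Since $R\leq N$, the last triple gives $\vartheta=9/14$. If $N$ is a prime power, then at most one $R_e$ exceeds $1$, and one of the first three triples gives $\vartheta=2/5$.

Let $p\|N$. The conductor exponent of $\sigma_f$ at $p$ is at most $1$, so inertia acts as $1\oplus\chi_p$, where $\chi_p$ is the $p$-component of $\chi$. The order of the inertia group of $\bar\sigma_f$ is then the order of $\chi_p$. If the order of $\chi$ is prime to $3$, it follows that $R_2R_3^2R_5\leq N$, and we use the fourth triple. If $\chi$ is quadratic, then $R_2R_3^2R_5^2\leq N$, and we use the fifth. If in addition $N$ is squarefree, then $R_3=R_5=1$, and we use the first.
\end{proof}

\begin{corollary}\label{cor:prime}
Let $q$ be an odd prime. Then
\[
 \dim S_1(\Gamma_1(q))=\begin{cases}\frac12\big(h(-q)-1\big)+O_\eps(q^{2/5+\eps}),&\text{if }q\equiv3\pmod4,\\
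 O_\eps(q^{2/5+\eps}),&\text{if }q\equiv1\pmod4.\end{cases}
\]
For $q\equiv3\pmod 4$ the same formula holds for $S_1\big(q,(\frac{\cdot}{q})\big)$, and both dimensions are asymptotic to $h(-q)/2$ as $q\to\infty$.
\end{corollary}

\begin{proof}
Dihedral newforms of level $q$ exist only for $q\equiv3\pmod4$. They are the $(h(-q)-1)/2$ theta series of the non-trivial class group characters of $\Q(\sqrt{-q})$, and they have character $(\frac\cdot q)$, see \cite{Se}. By the preceding proof, the character of an exotic newform of level $q$ has order at most $5$. The number of such characters is bounded, and Theorem \ref{thm:scalar} applies to each of them. The last assertion follows from Siegel's theorem.
\end{proof}

\section{Simple lattices}
\label{sect:7}

By \cite[Corollary 4.7]{BEF}, only finitely many modules $A$ with a bounded number of generators satisfy $S_{k,A}=\{0\}$ for some $k\geq3/2$ with $2k\equiv-\sig(A)\pmod4$. Weight one corresponds to lattices of signature $(2,0)$. Here the statement fails, even for cyclic modules. The proof does not use Theorem \ref{thm:ubl}.

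\begin{proposition}\label{prop:simple}
For every odd $n\geq1$, the lattice $\Z^2$ with the quadratic form $x^2+xy+\frac14(7^n+1)y^2$ is simple. In particular, there are infinitely many simple lattices of signature $(2,0)$.
\end{proposition}

\begin{proof}
The discriminant module is generated by $7^{-n}(-1,2)$ and is isomorphic to $A=(\Z/7^n\Z,\gamma^2/7^n)$. Let $F=\sum_\gamma F_\gamma\frake_\gamma\in S_{1,A}$. Then $F_\gamma(7^n\tau)$ lies in $S_1(\Gamma_1(7^{2n}))$. So it is a linear combination of forms $f(7^i\tau)$, where $f$ is a newform whose level is a power of $7$.

We claim that no such $f$ is exotic. Otherwise $\bar\sigma_f$ is tame, and a generator of inertia at $7$ is conjugate to its seventh power in the image. This excludes elements of order $5$ in $\Alt_5$. The images $\Alt_5$, $\Alt_4$ and $\Sym_4$ would thus give a quintic field of discriminant $49$, a quartic field of discriminant $49$, and a cubic field of discriminant $-7$, respectively. But the least absolute discriminants in degrees $5$, $4$ and $3$ are $1609$, $117$ and $23$, see \cite{Od}.

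Hence every $f$ is induced from $\Q(\sqrt{-7})$, and its Fourier coefficients are supported on norms of ideals. So every exponent in the Fourier expansion of $F_\gamma$ has the form $7^im$, where $i\in\Z$ and $m$ is a non-zero square modulo $7$. These exponents also lie in $-\gamma^2/7^n+\Z$, and $-1$ is not a square modulo $7$. It follows that $F_\gamma=0$ unless $\gamma$ lies in $H=7^{(n+1)/2}A$.

Thus $F(\tau)$ and $\rho_A(S)F(\tau)=\tau^{-1}F(-1/\tau)$ are both supported on $H$. The second vector is a multiple of the Fourier transform of the first, so it is invariant under translation by $H^\perp=7^{(n-1)/2}A$. Since $H^\perp$ is strictly larger than $H$, it vanishes. Therefore $F=0$.
\end{proof}

\begin{thebibliography}{BEF}

\bibitem[Al]{Al} \emph{Alp\"oge et al.}, Uniform Bombieri--Lang, formal proof in Lean (2026); reference [3] of \cite{BP}.

\bibitem[BP]{BP} \emph{O. Ben-Porath}, Enumerative Galois theory via uniform Bombieri--Lang, preprint (2026), arXiv:2612.46628.

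\bibitem[BG]{BG} \emph{M. Bhargava and E. Ghate}, On the average number of octahedral newforms of prime level, Math. Ann. \textbf{344} (2009), 749--768.

\bibitem[Bo]{Bo} \emph{R. E. Borcherds}, The Gross--Kohnen--Zagier theorem in higher dimensions, Duke Math. J. \textbf{97} (1999), 219--233.

\bibitem[BEF]{BEF} \emph{J. H. Bruinier, S. Ehlen and E. Freitag}, Lattices with many Borcherds products, Math. Comp. \textbf{85} (2016), 1953--1981.

\bibitem[Ca]{Ca} \emph{W. Casselman}, On some results of Atkin and Lehner, Math. Ann. \textbf{201} (1973), 301--314.

\bibitem[DS]{DS} \emph{P. Deligne and J.-P. Serre}, Formes modulaires de poids $1$, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 507--530.

\bibitem[Du]{Du} \emph{W. Duke}, The dimension of the space of cusp forms of weight one, Internat. Math. Res. Notices (1995), no.~2, 99--109.

\bibitem[FH]{FH} \emph{W. Fulton and J. Harris}, Representation theory, Graduate Texts in Mathematics \textbf{129}, Springer-Verlag (1991).

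\bibitem[JL]{JL} \emph{H. Jacquet and R. P. Langlands}, Automorphic forms on $\GL(2)$, Lecture Notes in Mathematics \textbf{114}, Springer-Verlag (1970).

\bibitem[JR]{JR} \emph{J. W. Jones and D. P. Roberts}, Sextic number fields with discriminant $(-1)^j2^a3^b$. In: Number theory (Ottawa, 1996), CRM Proc. Lecture Notes \textbf{19}, Amer. Math. Soc. (1999), 141--172.

\bibitem[Kl]{Kl} \emph{J. Kl\"uners}, The number of $S_4$-fields with given discriminant, Acta Arith. \textbf{122} (2006), 185--194.

\bibitem[MV]{MV} \emph{P. Michel and A. Venkatesh}, On the dimension of the space of cusp forms associated to $2$-dimensional complex Galois representations, Internat. Math. Res. Notices (2002), no.~38, 2021--2027.

\bibitem[Od]{Od} \emph{A. M. Odlyzko}, Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results, S\'em. Th\'eor. Nombres Bordeaux (2) \textbf{2} (1990), 119--141.

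\bibitem[Sch]{Sch} \emph{W. M. Schmidt}, Number fields of given degree and bounded discriminant, Ast\'erisque \textbf{228} (1995), 189--195.

\bibitem[Se]{Se} \emph{J.-P. Serre}, Modular forms of weight one and Galois representations. In: Algebraic number fields (Durham, 1975), Academic Press (1977), 193--268.

\bibitem[ST]{ST} \emph{A. Shankar and J. Tsimerman}, Heuristics for the asymptotics of the number of $S_n$-number fields, J. London Math. Soc. (2) \textbf{107} (2023).

\bibitem[Wo]{Wo} \emph{S. Wong}, Automorphic forms on $\GL(2)$ and the rank of class groups, J. Reine Angew. Math. \textbf{515} (1999), 125--153.

\end{thebibliography}
\end{document}
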